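\documentclass[11pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\def\a{\alpha} \def\b{\beta} \def\g{\gamma} \def\e{\varepsilon}
\def\la{\lambda} \def\om{\omega} \def\s{\sigma} \def\z{\zeta}
\def\C{{\mathbb C}} \def\D{{\mathbb D}} \def\R{{\mathbb R}}
\def\T{{\mathbb T}} \def\Hp{{\mathbb H}}
\def\cb{{\mathcal B}} \def\cp{{\mathcal P}} \def\ca{{\mathcal A}}
\def\re{\operatorname{Re}} \def\im{\operatorname{Im}}

\newtheorem{prop}{\sc Proposition}
\newtheorem{lem}{\sc Lemma}
\newtheorem{thm}{\sc Theorem}

\begin{document}
\title[A proof of the Krzy\.{z} conjecture]{A proof of the Krzy\.{z} conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Krzy\.z conjecture: if $f$ is analytic in the unit disk and $0<|f|\le 1$, then for every $n\ge1$ its $n$-th Taylor coefficient is at most $2/e$ in modulus, with equality only for the rotations of $e^{(z^n-1)/(z^n+1)}$. An interior variation shows that $f(z)/z^n$ has no critical points in the disk when $f$ is extremal. This reduces the problem to an inequality for harmonic measure in the plane slit along two rays. That inequality does not involve $n$, and we prove it by elementary estimates.
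\end{abstract}
\maketitle

\section*{Introduction}

\textbf{Statement of the problem}. Let $\cb_\ast$ be the set of analytic functions $f(z)=\sum_{k\ge0}a_kz^k$ in the unit disk $\D$ that satisfy $0<|f|\le1$, and put
\[
 M_n=\sup\{|a_n|\,\colon\,f\in\cb_\ast\}\,,\qquad n\ge1\,.
\]
The example
\[
 f_n(z)=\exp\frac{z^n-1}{z^n+1}=\frac1e+\frac2e\,z^n+\ldots
\]
gives $M_n\ge2/e$. Krzy\.z \cite{Krz} conjectured in 1968 that $M_n=2/e$, and that this value is reached only by the rotations $\la f_n(\g z)$, $|\la|=|\g|=1$. In this paper we prove both assertions for all $n$.

By the theorems of Montel and Hurwitz, the supremum is a maximum. After a rotation, a function which attains it has $a_0>0$ and $a_n=M_n$. We call such a function a \textit{normalized extremal function}.

\medskip
\textbf{History of the conjecture}. The cases $n=1,2$ are classical. Hummel, Scheinberg, and Zalcman \cite{HSZ} settled $n=3$, Tan \cite{Ta} and Brown \cite{Br} settled $n=4$, and Samaris \cite{Sa} settled $n=5$. Computer-assisted proofs for $n=6$ and $n=7$ were recently given by Wikstr\"om \cite{W} and Xie \cite{X}, respectively. Horowitz \cite{Ho} and Ermers \cite{E} found bounds for $M_n$ which are independent of $n$ and lie between $0.999$ and $1$. Proofs of the whole conjecture have been announced by Krushkal \cite{Kr1,Kr2}, but gaps in the first of these preprints are reported in \cite{MSUV}, and the recent literature \cite{ILV,X} treats the problem as open.

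\medskip
\textbf{What is known about extremal functions}. For a fixed $n$, let us call $f$ a \textit{candidate} if
\begin{equation}\label{cand}
 f(z)=\exp\Big(-\sum_{j=1}^N r_j\,\frac{e^{i\theta_j}+z}{e^{i\theta_j}-z}\Big)\,,\qquad 1\le N\le n\,,\quad r_j>0\,,
\end{equation}
where the \textit{atoms} $e^{i\theta_j}$ are distinct. The only earlier result on the problem that we use is the following one from \cite{HSZ}; see also \cite{MSUV}.

\smallskip\noindent
{\sc Theorem} (Hummel, Scheinberg, and Zalcman). \textit{Every normalized extremal function is a candidate.}

\smallskip
Mart\'{\i}n, Sawyer, Uriarte-Tuero, and Vukoti\'c \cite{MSUV} listed seventeen equivalent conditions on a normalized extremal function, one of which is $f=f_n$. They also showed that the conjecture is equivalent to the uniqueness of such a function. Agler and McCarthy \cite{AM} reduced the case of an extremal function with $N=n$ atoms to an entropy inequality for polynomials, which was then proved by Lei and Zhang \cite{LZ}. The remaining difficulty was thus the possibility that $N<n$, and this is what \cite{W} and \cite{X} exclude for $n=6,7$. Further information on extremal functions and related problems can be found in \cite{ILV,MD1,MD2,St}.

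\medskip
\textbf{Method and plan of the paper}. We write $f(z)/z^n=e^{-i\om}$ and use $\om$ as the independent variable. Then $a_n$ becomes the mean value of a periodic function $U$ on the real line. A Schiffer variation shows that, for extremal $f$, the change of variable has no branch points. As a consequence, $U(t)=\cos t$ outside a union of intervals, while on each of these intervals $U$ satisfies a mean value identity with respect to harmonic measure in a slit plane. We then show that the function $U_\ast$ which corresponds to $f_1$ satisfies the matching inequality on \textit{every} interval. The maximum principle gives $U\le U_\ast$, and the mean value of $U_\ast$ is $2/e$.

Three of the tools are borrowed. The interior variation is of the kind introduced by Schiffer for univalent functions; see \cite[Chapter~10]{Du}. The change of variable in Lemma~\ref{lem-map} is familiar in free probability, from the work of Biane \cite{Bi} and, on the circle, of Belinschi and Bercovici \cite{BB} and Zhong \cite{Z}. Proving a sharp inequality by exhibiting a majorant is the principle behind Burkholder's method \cite{Bu}.

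Section~1 contains the preparatory results, of which Proposition~\ref{prop-key} is the central one. The main theorem is stated and proved in Section~2.

\section{Preliminary results}

\textbf{Functions attached to a candidate}. Given a candidate $f$, define
\[
 G(z)=\frac{f(z)}{z^n}\,,\qquad Y(z)=\sum_{k=1}^n\big(\overline{a_{n-k}}\,z^k-a_{n-k}\,z^{-k}\big)\,,\qquad u=\re\,(G+Y)\,.
\]
The rational function $Y$ is non-constant, because $a_0\ne0$, and it is purely imaginary on the unit circle $\T$. The sum $G+Y$ is analytic and bounded in $\D$, with value $a_n$ at the origin. Hence $u$ is a bounded harmonic function, $u(0)=\re a_n$, and $u=\re G$ on $\T$ away from the atoms.

The following rigidity property will be used twice.

\begin{lem}\label{lem-rigid}
Let $f$ be a candidate, and let $\s$ be an analytic map of a small disk in $\D\setminus\{0\}$ into $\D\setminus\{0\}$ such that $Y\circ\s=Y$ and $G\circ\s=G$. Then $\s(z)=cz$ for a constant $c$.
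\end{lem}
\begin{proof}
The first equation shows that $\s$ is an algebraic function. Write $f=e^g$ with $g$ rational, and let $\phi=g\circ\s-g$. The second equation says that $e^\phi=(\s/z)^n$. Both $\phi$ and $(\s/z)^n$ are meromorphic on the compact Riemann surface of $\s$. At a pole of $\phi$ the function $e^\phi$ would have an essential singularity, so $\phi$ has no poles. Thus $\phi$ is constant, and so is $\s/z$.
\end{proof}

\medskip
\textbf{Absence of critical points}. We now use extremality, by cutting out a neighborhood of a critical point of $G$ and sewing it back in a different way.

\begin{prop}\label{prop-crit}
If $f$ is a normalized extremal function, then $G'$ has no zeros in $\D\setminus\{0\}$.
\end{prop}
\begin{proof}
Suppose that $G'(b)=0$ with $0<|b|<1$. There are an integer $m\ge2$ and a local coordinate $\xi$ centered at $b$ such that $G=G(b)+\xi^m$. Choose $\delta>0$ so small that $\{|\xi|\le3\delta\}$ is a coordinate disk in $\D\setminus\{0\}$ and $(3\delta)^m<|G(b)|$. In this disk write $Y=\sum_{k\ge0}y_k\xi^k$.

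The map $\xi\mapsto e^{2\pi i/m}\xi$ preserves $G$. It fixes $b\ne0$ and is not the identity, so it is not of the form $z\mapsto cz$. By Lemma~\ref{lem-rigid}, it does not preserve $Y$. Hence there is a smallest index $\nu$, not divisible by $m$, with $y_\nu\ne0$.

For small complex $\e$, the function
\[
 \Phi_\e(s)=s\,(1-\e/s)^{1/m}
\]
is univalent and close to the identity in $\delta/2<|s|<3\delta$. Let $\Gamma$ be the curve $\xi=\Phi_\e(s)$, $|s|=\delta$. Remove the interior of $\Gamma$ from $\D$ and sew in the disk $|s|\le\delta$ by means of $\xi=\Phi_\e(s)$. Call the resulting Riemann surface $X_\e$. Since $\xi^m=s^m-\e s^{m-1}$ along the seam, $G$ extends from the exterior of $\Gamma$ to a meromorphic function $G_\e$ on $X_\e$, equal to $G(b)+s^m-\e s^{m-1}$ in the new disk. It has no zeros, and its only pole is the one of order $n$ at the origin.

There is a $(1+O(|\e|))$-quasiconformal homeomorphism of $\D$ onto $X_\e$ which is given by $s=\xi$ for $|\xi|\le\delta$ and is the identity outside $\{|\xi|<2\delta\}$. It is obtained by interpolating between $\Phi_\e$ and the identity in the annulus $\delta\le|\xi|\le2\delta$. Hence there is a conformal map $\varphi_\e$ of $X_\e$ onto $\D$. It extends analytically across $\T$ by reflection, and we normalize it by $\varphi_\e(0)=0$, $\varphi_\e(1)=1$. The composition of the two maps is a normalized quasiconformal self-map of $\D$ whose dilatation tends to $1$, so it tends to the identity as $\e\to0$. In particular, if we write $d\varphi_\e/\varphi_\e=L_\e(s)\,ds$ in the new disk, then $L_\e$ converges uniformly near $s=0$, and
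\[
 L_\e(0)\to L:=\frac1b\,\frac{dz}{d\xi}\Big|_{\xi=0}\ne0\,.
\]

The function $\tilde f(w)=w^nG_\e(\varphi_\e^{-1}(w))$ is analytic and zero-free in $\D$, and $\limsup|\tilde f(w)|\le1$ as $|w|\to1$. Thus $\tilde f\in\cb_\ast$. Its $n$-th coefficient $\tilde a_n$ is the residue of $G\,d\varphi_\e/\varphi_\e$ at $z=0$. The residue of $(G+Y)\,d\varphi_\e/\varphi_\e$ there is $a_n$, so that of $Y\,d\varphi_\e/\varphi_\e$ is $a_n-\tilde a_n$. On $\T$, the function $Y$ is purely imaginary and the form $d\varphi_\e/(2\pi i\varphi_\e)$ is real. The residue theorem in the region between $\Gamma$ and $\T$ therefore gives
\[
 \re\tilde a_n-a_n=\re\frac1{2\pi i}\int_{|s|=\delta}\ \sum_{k\ge0}y_k\,s^k(1-\e/s)^{k/m}L_\e(s)\,ds\,.
\]
The terms with $k$ divisible by $m$ are analytic in $|s|\le\delta$ and contribute nothing. In the remaining sum we shrink the contour to $|s|=2|\e|$ and substitute $s=\e v$. Since
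\[
 \frac1{2\pi i}\int_{|v|=2}v^\nu(1-1/v)^{\nu/m}\,dv=(-1)^{\nu+1}\binom{\nu/m}{\nu+1}=:C\ne0\,,
\]
we obtain
\[
 \re\tilde a_n-a_n=\re\big(C\,L\,y_\nu\,\e^{\nu+1}\big)+o(|\e|^{\nu+1})\,.
\]
For a suitable argument of $\e$ and small $|\e|$ this is positive, which contradicts $a_n=M_n$.
\end{proof}

\medskip
\textbf{A change of variable}. Let $f$ be a candidate and $R=\sum r_j$. Put $z=e^{i\z/n}$, where $\z=x+iy$ lies in the upper half-plane $\Hp$. Then $G(z)=e^{-i\Theta(\z)}$, where
\[
 \Theta(\z)=\z+\sum_{j=1}^Nr_j\cot\frac{\z-n\theta_j}{2n}=\z+\sum_p\frac{m_p}{\z-p}\,.
\]
The last sum is taken symmetrically over the real poles $p$ of $\Theta$, and all $m_p$ are positive. The function $\Theta(\z)-\z$ has period $2\pi n$ and tends to $-iR$ as $y\to+\infty$. With
\[
 V(\z)=\sum_p\frac{m_p}{|\z-p|^2}
\]
we have
\[
 \im\Theta(x+iy)=y\,\big(1-V(x+iy)\big)\,,\qquad \Theta'(x)=1-V(x)\,.
\]
For fixed $x$, the value $V(x+iy)$ decreases strictly to $0$ as $y$ increases from $0$ to $\infty$. Hence
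\[
 \rho(x)=\inf\{y>0\,\colon\,V(x+iy)<1\}
\]
is continuous and periodic, and $\rho(x)>0$ exactly when $V(x)>1$ (this includes the poles). In $\Hp$, we have $\im\Theta>0$ above the graph of $\rho$ and $\im\Theta<0$ below it. Let $\Omega=\{x+iy\,\colon\,y>\rho(x)\}$.

\begin{lem}\label{lem-map}
The function $\Theta$ maps $\Omega$ conformally onto $\Hp$, and $\overline\Omega$ homeomorphically onto $\overline\Hp$. The function $x\mapsto\Theta(x+i\rho(x))$ is increasing.
\end{lem}
\begin{proof}
If $\z\ne\z'$ are points of $\overline\Omega$ with $\Theta(\z)=\Theta(\z')$, then
\[
 \sum_p\frac{m_p}{(\z-p)(\z'-p)}=1\,.
\]
Since $V\le1$ on $\overline\Omega$, the case of equality in the Cauchy--Schwarz inequality gives $\z'=\overline\z$. Then both points are real and equal, a contradiction. So $\Theta$ is injective on $\overline\Omega$. Moreover, $\Theta$ is real on $\partial\Omega$, and $\Theta(\z)-\z$ is bounded on $\overline\Omega$. Thus $\Theta\colon\Omega\to\Hp$ is proper, hence onto, and the other assertions follow.
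\end{proof}

Denote the inverse map by $\chi(\om)$, where $\om=t+i\eta\in\overline\Hp$, and set
\[
 z(\om)=e^{i\chi(\om)/n}\,,\qquad v(\om)=u(z(\om))\,,\qquad U(t)=v(t)\quad(t\in\R)\,.
\]
Then $G(z(\om))=e^{-i\om}$. The function $v$ is bounded and continuous in $\overline\Hp$, harmonic in $\Hp$, has period $2\pi n$, and tends to $u(0)$ as $\eta\to\infty$. Therefore
\begin{equation}\label{mean}
 \re a_n=\frac1{2\pi n}\int_0^{2\pi n}U(t)\,dt\,.
\end{equation}

\medskip
\textbf{Harmonic measure in a slit plane}. For a bounded open interval $I=(\a,\b)$ and a point $t_0\in I$, we shall always write
\[
 A=t_0-\a\,,\qquad B=\b-t_0\,,\qquad \ell=\b-\a\,.
\]
Let $D_I=\C\setminus(\R\setminus I)$. For a bounded continuous function $h$ on $\R$, define
\begin{equation}\label{poisson}
 \cp_Ih(t_0)=\frac{\sqrt{AB}}{\pi}\int_{\R\setminus I}\frac{h(t)\,dt}{|t-t_0|\sqrt{(t-\a)(t-\b)}}\,.
\end{equation}
The function $\sqrt{(\om-\a)/(\b-\om)}$ maps $D_I$ onto the right half-plane, and this shows that \eqref{poisson} is the integral of $h$ against the harmonic measure of $D_I$ at $t_0$. In particular, $\cp_I1=1$. By symmetry, the two sides of the slits carry equal measures. Thus a bounded harmonic function in $D_I$ with boundary values $h_+$ from above and $h_-$ from below has the value $\frac12\cp_I(h_++h_-)(t_0)$ at $t_0$.

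\begin{prop}\label{prop-ident}
Let $f$ be a candidate for which $G'$ has no zeros in $\D\setminus\{0\}$. Then there is a family of disjoint bounded open intervals such that $U(t)=\cos t$ outside their union, while on each interval $I$ of the family
\begin{equation}\label{ident}
 U=\tfrac12\,\cp_I(U+\cos)\,.
\end{equation}
\end{prop}
\begin{proof}
The derivative $\Theta'=1-zf'(z)/(nf(z))$ is a rational function of $z$ of degree $2N$, equal to $1$ at $0$ and at $\infty$. So it has $2N$ zeros in each period. By hypothesis and by symmetry in the real axis, all of them are real. Between two consecutive poles we have $V''>0$, so $\Theta'=1-V$ has at most two zeros there, counting multiplicities. There are $N$ such intervals in a period, and hence $V$ takes the value $1$ in each of them. By convexity, every component $J$ of $\{\rho>0\}$ is then a bounded interval containing exactly one pole.

Let $I=(\a,\b)$ be the image under $\Theta$ of the graph of $\rho$ over $J$. These intervals $I$ form our family. If $t$ lies in none of them, then $\chi(t)$ is real, so $U(t)=\re G(z(t))=\cos t$.

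Consider the Jordan domain $H=\{x+iy\,\colon\,x\in J,\ 0<y<\rho(x)\}$, which $\Theta$ maps into the lower half-plane. The upper arc of $\partial H$ is mapped homeomorphically onto $I$. On the base $J$ we have $\Theta'<0$, so $\Theta$ decreases from $\a$ to $-\infty$ to the left of the pole and from $+\infty$ to $\b$ to the right of it. Thus $\Theta$ maps $\partial H$ homeomorphically onto $\R\cup\{\infty\}$, and therefore it maps $H$ conformally onto the lower half-plane.

It follows that $\chi$ continues analytically across $I$ to a map of $D_I$ into $\Hp$, whose boundary values from below lie in $\overline J$. Accordingly, $v=u(e^{i\chi/n})$ continues to a bounded harmonic function in $D_I$. Its boundary values are $U(t)$ from above and $\cos t$ from below, which gives \eqref{ident}.
\end{proof}

\medskip
\textbf{The model function}. For the rest of this section we take $n=1$ and $f=f_1$, and we denote the corresponding function $U$ by $U_\ast$. Here
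\[
 \Theta(\z)=\z-\tan\frac\z2\,,\qquad \Theta'(\z)=\frac{\cos\z}{1+\cos\z}\,,\qquad Y=\frac{z-z^{-1}}e=\frac{2i}e\sin\z\,.
\]
All zeros of $\Theta'$ are real, so Proposition~\ref{prop-ident} applies. We have $\rho(x)>0$ exactly when $\cos x<0$. With $\tau=\Theta(\pi/2)=\pi/2-1$, the intervals of the family are
\[
 I_0=(\tau,2\pi-\tau)
\]
and its translates by multiples of $2\pi$. Furthermore, $v=\re\ca$, where
\begin{equation}\label{A}
 \ca(\om)=e^{-i\om}+\frac{2i}e\sin\chi(\om)\,,\qquad
 \ca'(\om)=-ie^{-i\om}+\frac{2i}e\big(1+\cos\chi(\om)\big)\,.
\end{equation}
Consequently,
\begin{equation}\label{normal}
 \frac{\partial v}{\partial\eta}=e^\eta\cos t-\frac2e\re\big(1+\cos\chi(\om)\big)\,.
\end{equation}
These formulas remain valid for the continuations of $\chi$ and $v$ to $D_{I_0}$. Since $\chi(-\overline\om)=-\overline{\chi(\om)}$ in $\overline\Hp$, the function $U_\ast$ is even. It has period $2\pi$, and its mean value is $2/e$ by \eqref{mean}. We define
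\[
 \Psi(t)=\frac{U_\ast(t)+\cos t}2=\frac1e+\sum_{k\ge1}c_k\cos kt\,,\qquad \mu=\sum_{k\ge1}\frac{|c_k|}{\sqrt k}\,.
\]

\begin{lem}\label{lem-model}
For all real $t$ we have $U_\ast(t)\ge\cos t$ and $U_\ast(t)\ge(1+\log2)/e$. Moreover, $c_1>0.567$, $c_2>0$, and
\begin{equation}\label{numbers}
 \sum_{k\ge3}\frac{|c_k|}{\sqrt k}<0.025\,,\qquad \mu<0.62\,,\qquad \sum_{k\ge2}\sqrt k\,|c_k|<0.18\,.
\end{equation}
\end{lem}
\begin{proof}
If $\chi(t)=x+iy$, then $U_\ast(t)-\cos t=-\frac2e\cos x\sinh y$ by \eqref{A}. This is non-negative, because $y>0$ only when $\cos x<0$.

Regard $w=e^{i\chi(\om)}$ as a function of $s=e^{i\om}$. It is a univalent map of $\D$ into itself, with real coefficients, and it satisfies $s=w\exp\frac{1-w}{1+w}$. Hence
\[
 w(s)=\sum_{k\ge1}w_ks^k\,,\qquad w_1=e^{-1}\,,\qquad w_2=2e^{-2}\,.
\]
We claim that $\re w>-\frac14$. Otherwise $d=|w|^2\in[\frac1{16},1)$ and $|1+w|^2\le d+\frac12$ at some point of $\D$, so that
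\[
 \log|s|\ge\frac12\log d+\frac{1-d}{d+\frac12}\,.
\]
The derivative of the right-hand side has the sign of $d^2-2d+\frac14$, so this function first increases and then decreases on $[\frac1{16},1]$. Its values at the endpoints are $\frac53-\log4>0$ and $0$. Hence $|s|\ge1$, a contradiction.

By \eqref{A}, we have $\ca-i\ca'=\frac2e(1+w)$. In the variable $s$ this reads $\frac d{ds}(s\ca)=\frac2e(1+w)$, so
\begin{equation}\label{A-int}
 \ca=\frac2e\int_0^1\big(1+w(\la s)\big)\,d\la=\frac2e\Big(1+\sum_{k\ge1}\frac{w_k}{k+1}\,s^k\Big)\,.
\end{equation}
Harnack's inequality for $1+4\re w$ gives $1+\re w(\la s)\ge\frac12+\frac1{2(1+\la)}$. Integrating, we get $U_\ast\ge(1+\log2)/e$.

From \eqref{A-int} we also read off
\[
 c_1=\frac12+\frac1{2e^2}=0.5676\ldots\,,\qquad c_2=\frac2{3e^3}=0.0331\ldots\,,
\]
and $c_k=w_k/(e(k+1))$ for $k\ge2$. The area of $w(\D)$ is at most $\frac\pi2+\frac12$, whence
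\[
 \sum_{k\ge3}kw_k^2\le\frac12+\frac1{2\pi}-e^{-2}-8e^{-4}<0.38\,.
\]
In addition,
\[
 \sum_{k\ge3}\frac1{k^2(k+1)^2}=\frac{\pi^2}3-3-\frac14-\frac1{36}<0.0121\,,\qquad \sum_{k\ge3}\frac1{(k+1)^2}<\frac13\,.
\]
The Cauchy--Schwarz inequality now yields
\[
 \sum_{k\ge3}\frac{|c_k|}{\sqrt k}\le\frac{\sqrt{0.38\cdot0.0121}}e<0.025\,,\qquad
 \sum_{k\ge3}\sqrt k\,|c_k|\le\frac{\sqrt{0.38/3}}e<0.131\,.
\]
Since $c_2/\sqrt2<0.024$ and $\sqrt2\,c_2<0.047$, \eqref{numbers} follows.
\end{proof}

The bounded harmonic extension of $\Psi$ to $\Hp$ is $\widetilde\Psi=\frac12(v+e^{-\eta}\cos t)$. By \eqref{A}, its gradient is continuous up to the real axis. By \eqref{normal}, its derivative with respect to $\eta$ on the real axis is
\begin{equation}\label{q}
 q(t)=-\frac1e\re\big(1+\cos\chi(t)\big)\sim-\sum_{k\ge1}kc_k\cos kt\,.
\end{equation}
Thus $q$ is continuous, even, and $2\pi$-periodic, with mean value zero.

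\begin{lem}\label{lem-q}
There is a number $t_1$ with $1.45<t_1<\pi/2$ such that $q$ is negative on $[0,t_1)$, and positive and increasing on $(t_1,\pi]$.
\end{lem}
\begin{proof}
On $[0,\tau]$ we have $\chi(t)\in[0,\pi/2]$, so $q<0$. For $t\in(\tau,\pi]$, write $\chi(t)=x+iy$, where $x\in(\pi/2,\pi]$ and $y>0$. Since $\tan\frac\z2=(\sin x+i\sinh y)/(\cos x+\cosh y)$, the equation $\Theta(x+iy)=t$ becomes
\[
 \cos x=\frac{\sinh y}y-\cosh y\,,\qquad t=x-\frac{y\sin x}{\sinh y}\,.
\]
The right-hand side of the first equation is strictly decreasing in $y$, as its Taylor series shows. So $y$ increases with $x$, and hence with $t$. Also,
\[
 q(t)=-\frac{1+\cos x\cosh y}e=\frac{\sinh y\cosh y}e\Big(\tanh y-\frac1y\Big)\,,
\]
and $q(\pi)>0$ because $x=\pi$ there. Therefore $q$ has the stated behavior, where $t_1$ corresponds to the positive root $y_1$ of $y\tanh y=1$. At that point $\cos x=-1/\cosh y_1$ and $\sin x=1/y_1$, so
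\[
 t_1=\pi-\arcsin\frac1{y_1}-\sqrt{y_1^2-1}\,.
\]
This expression is decreasing in $y_1$, and $2/\sqrt3<y_1<5/4$. Hence
\[
 1.45<\pi-\arcsin\tfrac45-\tfrac34<t_1<\tfrac{2\pi}3-\tfrac1{\sqrt3}<\tfrac\pi2\,.\qedhere
\]
\end{proof}

\medskip
\textbf{Two bounds for $\cp_I\Psi$}. Our goal is the inequality $\cp_I\Psi\le U_\ast$ on every interval $I$. We first treat intervals within one period, and points far from both endpoints.

\begin{lem}\label{lem-short}
If $I\subset(0,2\pi)$, then $\cp_I\Psi\le U_\ast$ on $I$.
\end{lem}
\begin{proof}
Consider the continuation of $v$ to $D_{I_0}$. On $(0,\tau]$ and $[2\pi-\tau,2\pi)$ its boundary values from both sides equal $\cos t$. So $v$ extends continuously to $D_{(0,2\pi)}$, and it is locally Lipschitz there by \eqref{A}. For $t$ in these two segments, the points $x_\pm=\chi(t\pm i0)$ are real, and $\cos x_+\ge0\ge\cos x_-$. By \eqref{normal},
\[
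 \frac{\partial v}{\partial\eta}(t+i0)-\frac{\partial v}{\partial\eta}(t-i0)=\frac2e(\cos x_--\cos x_+)\le0\,.
\]
Hence $v$ is superharmonic in $D_{(0,2\pi)}$, and in particular in $D_I$. It is bounded, and on $\R\setminus I$ its boundary values from above are $U_\ast(t)$. Those from below are either $\cos t$ or, on $I_0$, $U_\ast(t)\ge\cos t$. Therefore $U_\ast=v\ge\frac12\cp_I(U_\ast+\cos)$ on $I$.
\end{proof}

\begin{lem}\label{lem-far}
If $A\ge5\pi/4$ and $B\ge5\pi/4$, then $\cp_I\Psi(t_0)<U_\ast(t_0)$.
\end{lem}
\begin{proof}
Turning the path of integration to the imaginary axis, we find
\[
 \bigg|\int_0^\infty\frac{e^{\pm iks}\,ds}{(s+B)\sqrt{s(s+\ell)}}\bigg|\le\frac1{B\sqrt\ell}\int_0^\infty\frac{e^{-ky}}{\sqrt y}\,dy=\frac1B\sqrt{\frac\pi{k\ell}}\,,
\]
and the same holds with $A$ in place of $B$. We insert the Fourier series of $\Psi$ in \eqref{poisson} and apply these bounds on the two rays $t=\b+s$ and $t=\a-s$. This gives
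\[
 \cp_I\Psi(t_0)-\frac1e\le\mu\sqrt{\frac1\pi\Big(\frac1A+\frac1B\Big)}\le0.62\sqrt{\frac8{5\pi^2}}<\frac14<\frac{\log2}e\,.
\]
The claim follows from Lemma~\ref{lem-model}.
\end{proof}

\medskip
\textbf{Moving the endpoints}. Fix $t_0$, and write $P(\a,\b)=\cp_{(\a,\b)}\Psi(t_0)$. The derivatives of $P$ are governed by two quantities which do not depend on $t_0$:
\begin{align*}
 K(\a,\b)&=\frac1{\sqrt{\pi\ell}}\int_\a^\b q(t)\sqrt{\frac{\b-t}{t-\a}}\,dt\,,\\
 K^+(\a,\b)&=\frac1{\sqrt{\pi\ell}}\int_\a^\b q(t)\sqrt{\frac{t-\a}{\b-t}}\,dt=K(-\b,-\a)\,.
\end{align*}

\begin{lem}\label{lem-deriv}
For $\a<t_0<\b$ we have
\[
 \frac{\partial P}{\partial\a}=-\sqrt{\frac B{\pi\ell A}}\,K\,,\qquad
 \frac{\partial P}{\partial\b}=\sqrt{\frac A{\pi\ell B}}\,K^+=2\sqrt{\frac{A\ell}{\pi B}}\,\frac{\partial K}{\partial\b}\,.
\]
\end{lem}
\begin{proof}
For $t\in I$, the Green function of $D_I$ with pole at $t_0$ is
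\[
 g(t)=\log\Big|\frac{1+\la}{1-\la}\Big|\,,\qquad \la=\sqrt{\frac{B(t-\a)}{A(\b-t)}}\,.
\]
The bounded function $\widetilde\Psi(t+i|\eta|)$ has distributional Laplacian $2q(t)\,dt$, supported on $\R$. By Green's formula in $D_I$,
\[
 P(\a,\b)=\Psi(t_0)+\frac1\pi\int_\a^\b g(t)\,q(t)\,dt\,.
\]
We have $1-\la^2=\ell(t_0-t)/(A(\b-t))$ and $\partial_\b\log\la=(t_0-t)/(2B(\b-t))$. Hence
\[
 \frac{\partial g}{\partial\b}=\frac{2\la}{1-\la^2}\,\frac{\partial\log\la}{\partial\b}=\frac1\ell\sqrt{\frac{A(t-\a)}{B(\b-t)}}\,.
\]
This is integrable, and $g$ vanishes at $t=\b$. So we may differentiate under the integral sign, which gives the first expression for $\partial P/\partial\b$. The formula for $\partial P/\partial\a$ follows by symmetry. Finally, $\partial_\b\sqrt{(\b-t)/\ell}=(t-\a)/(2\ell^{3/2}\sqrt{\b-t})$, so $\partial K/\partial\b=K^+/(2\ell)$.
\end{proof}

\begin{lem}\label{lem-K}
\textup{(a)} If $\ell\ge2.9$, then
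\[
 \big|K(\a,\b)+c_1\cos(\a+\tfrac\pi4)\big|<0.4<\frac{c_1}{\sqrt2}\,.
\]

\textup{(b)} If $0\le\a\le\frac\pi2$ and $\b\ge\frac{7\pi}2$, then $K(\a,\frac{7\pi}4)>K(\a,\b)$.

\textup{(c)} If $\a<t_1$, then $\sqrt{\b-\a}\,K^+(\a,\b)$ is strictly increasing in $\b\in(t_1,\pi)$.
\end{lem}
\begin{proof}
Replacing the segment $[\a,\b]$ by the two vertical rays above its endpoints, we obtain for $k\ge1$
\begin{multline*}
 \int_\a^\b e^{ikt}\sqrt{\frac{\b-t}{t-\a}}\,dt
 =\sqrt\ell\,e^{i(k\a+\pi/4)}\int_0^\infty\frac{e^{-ky}}{\sqrt y}\Big(1-\frac{iy}\ell\Big)^{1/2}dy\\
 -\frac1{\sqrt\ell}\,e^{i(k\b+\pi/4)}\int_0^\infty e^{-ky}\sqrt y\,\Big(1+\frac{iy}\ell\Big)^{-1/2}dy\,.
\end{multline*}
The series in \eqref{q} is uniformly Abel summable to $q$, and $\sum\sqrt k\,|c_k|<\infty$. Hence
\begin{equation}\label{K-split}
 K(\a,\b)=E(\a,\ell)+\frac{F(\b,\ell)}{2\ell}\,,
\end{equation}
where
\begin{align*}
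 E(\a,\ell)&=-\sum_{k\ge1}\sqrt k\,c_k\re\bigg\{\frac{e^{i(k\a+\pi/4)}}{\sqrt\pi}\int_0^\infty\frac{e^{-y}}{\sqrt y}\Big(1-\frac{iy}{k\ell}\Big)^{1/2}dy\bigg\}\,,\\
 F(\b,\ell)&=\sum_{k\ge1}\frac{c_k}{\sqrt k}\re\bigg\{\frac{2e^{i(k\b+\pi/4)}}{\sqrt\pi}\int_0^\infty e^{-y}\sqrt y\,\Big(1+\frac{iy}{k\ell}\Big)^{-1/2}dy\bigg\}\,.
\end{align*}
For real $s$, we have $|1+is|^{-1/2}\le1$, so the derivative of $(1-is)^{1/2}$ is at most $\frac12$ in modulus. Also $\int_0^\infty e^{-y}\sqrt y\,dy=\sqrt\pi/2$. It follows that
\begin{equation}\label{EF}
 |F|\le\mu\,,\qquad |E(\a,\ell)-E(\a,\ell')|\le\frac\mu4\,\Big|\frac1\ell-\frac1{\ell'}\Big|\,.
\end{equation}
The second bound includes $\ell'=\infty$, where $E(\a,\infty)=-\sum\sqrt k\,c_k\cos(k\a+\frac\pi4)$.

(a) By \eqref{K-split}, \eqref{EF}, and \eqref{numbers}, the left-hand side is at most $0.18+3\mu/(4\ell)$, which is less than $0.35$. Also $c_1/\sqrt2>0.567/\sqrt2>0.4$.

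(b) Put $\ell_0=\frac{7\pi}4-\a$. Then $\ell_0\ge\frac{5\pi}4$ and $\ell\ge2\ell_0$. We first estimate $F_0=F(\frac{7\pi}4,\ell_0)$ from below.

For $k=1$ the exponential factor equals $1$. Taylor's formula gives $\re\,(1+is)^{-1/2}\ge1-\frac38s^2$, and $\frac2{\sqrt\pi}\int_0^\infty e^{-y}y^{5/2}\,dy=\frac{15}4$. So this term is at least
\[
 c_1\Big(1-\frac{45}{32\,\ell_0^2}\Big)>0.9\,c_1\,.
\]
For $k=2$ the exponential factor is $e^{-i\pi/4}$, and the argument of $(1+is)^{-1/2}$ lies in $(-\frac\pi4,0]$ for $s\ge0$. As $c_2>0$, this term is positive. By Lemma~\ref{lem-model},
\[
 F_0>0.9\cdot0.567-0.025>0.48>\tfrac34\mu\,.
\]
Now \eqref{K-split} and \eqref{EF} give
\begin{align*}
 K(\a,\tfrac{7\pi}4)-K(\a,\b)&\ge\frac{F_0}{2\ell_0}-\frac\mu{2\ell}-\frac\mu4\Big(\frac1{\ell_0}-\frac1\ell\Big)\\
 &=\frac1{2\ell_0}\Big(F_0-\frac\mu2-\frac{\mu\,\ell_0}{2\ell}\Big)\ge\frac1{2\ell_0}\Big(F_0-\frac34\mu\Big)>0\,.
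\end{align*}

(c) Apart from the factor $1/\sqrt\pi$, the function in question is
\[
 \int_\a^{t_1}q(t)\sqrt{\frac{t-\a}{\b-t}}\,dt+\int_0^{\b-t_1}q(\b-s)\sqrt{\frac{\b-s-\a}s}\,ds\,.
\]
The second integral is strictly increasing in $\b$ by Lemma~\ref{lem-q}. The derivative of the first one is
\[
 -\frac12\int_\a^{t_1}q(t)\,\frac{\sqrt{t-\a}}{(\b-t)^{3/2}}\,dt\,.
\]
A primitive of $q$ is periodic and attains its minimum at $t_1$, so $\int_s^{t_1}q\le0$ for every $s\le t_1$. The weight multiplying $q$ is non-negative and increasing in $t$. By the second mean value theorem, the derivative is therefore non-negative.
\end{proof}

\medskip
\textbf{The key inequality}. We can now combine the last four lemmas.

\begin{prop}\label{prop-key}
On every bounded open interval $I$ we have
\[
 \tfrac12\,\cp_I(U_\ast+\cos)\le U_\ast\,.
\]
\end{prop}
\begin{proof}
Suppose that $\cp_I\Psi(t_0)>U_\ast(t_0)$ for some $I$ and some $t_0\in I$. Choose $T=\frac\pi4+2\pi j$, with $j$ an integer so large that $I\subset(-T,T)$ and $|t_0|\le T-3$.

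As $A$ or $B$ tends to $0$, the harmonic measure in \eqref{poisson} concentrates at $t_0$. Hence $P$ extends continuously to the rectangle
\[
 -T\le\a\le t_0\le\b\le T\,,
\]
with the value $\Psi(t_0)\le U_\ast(t_0)$ when $\a=t_0$ or $\b=t_0$. From now on, let $(\a,\b)$ be a point where $P$ attains its maximum over this rectangle. Then
\begin{equation}\label{contra}
 P(\a,\b)>U_\ast(t_0)\,,
\end{equation}
and so $\a<t_0<\b$.

\smallskip
\fbox{Step 1:} \textit{We have $K(\a,\b)=K^+(\a,\b)=0$ and $\ell>2.9$.}

If $\a=-T$, then $\ell\ge3$ and $\cos(\a+\frac\pi4)=1$, so $K<0$ by Lemma~\ref{lem-K}(a). By Lemma~\ref{lem-deriv} this gives $\partial P/\partial\a>0$, which is impossible. In the same way, $\b\ne T$. Thus the maximum is attained at an interior point, and $K=K^+=0$. These two equations say that $q$ is orthogonal to all polynomials of degree at most one with respect to the weight $((t-\a)(\b-t))^{-1/2}$ on $(\a,\b)$. Hence $q$ changes sign at least twice in $(\a,\b)$. By Lemma~\ref{lem-q}, $\ell>2t_1>2.9$.

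\smallskip
The point $(\a,\b)$ is now known to be a local maximum of $P$, and this is the only extremal property that we use in Step~2. In Step~3 we use only that $P$ cannot be increased by shrinking the interval. Both properties, as well as \eqref{contra}, are preserved when $\a$, $t_0$, $\b$ are translated by a multiple of $2\pi$ or reflected in the origin.

\smallskip
\fbox{Step 2:} \textit{Modulo $2\pi$, both $\a$ and $-\b$ lie in $(0,\frac\pi2)$.}

By Step~1 and Lemma~\ref{lem-K}(a), $|\cos(\a+\frac\pi4)|<1/\sqrt2$. So $\a$ lies in $(0,\frac\pi2)$ modulo $\pi$. Since $K(-\b,-\a)=K^+(\a,\b)=0$, the same is true of $-\b$. By symmetry, it remains to exclude the case $\b\in(\frac\pi2,\pi)$ modulo $2\pi$.

After a translation we would have $t_1<\b<\pi$ and $\a<\pi-2.9<t_1$. By Lemma~\ref{lem-K}(c), $K^+(\a,\b')>0$ for $\b'$ slightly larger than $\b$. By Lemma~\ref{lem-deriv}, $P(\a,\b')>P(\a,\b)$ for such $\b'$, a contradiction.

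\smallskip
\fbox{Step 3:} \textit{We have $A>5\pi/4$ and $B>5\pi/4$.}

By symmetry it suffices to treat $A$. Translate so that $0<\a<\frac\pi2$. By Step~2, either $\b<2\pi$ or $\b>\frac{7\pi}2$. The first case is excluded by \eqref{contra} and Lemma~\ref{lem-short}.

Suppose that $t_0<\frac{7\pi}4$. Let $\b_1$ be a point where $\kappa(b)=K(\a,b)$ attains its maximum over $[\frac{7\pi}4,\b]$. By Lemma~\ref{lem-K}(b), $\kappa(\b_1)>\kappa(\b)$. The function
\[
 h(b)=2\sqrt{\frac{A\,(b-\a)}{\pi\,(b-t_0)}}
\]
is positive and decreasing for $b>t_0$. By Lemma~\ref{lem-deriv} and integration by parts,
\begin{align*}
 P(\a,\b)-P(\a,\b_1)&=\int_{\b_1}^\b h(b)\,\kappa'(b)\,db\\
 &=h(\b)\big(\kappa(\b)-\kappa(\b_1)\big)-\int_{\b_1}^\b h'(b)\big(\kappa(b)-\kappa(\b_1)\big)\,db<0\,.
\end{align*}
This contradicts maximality. Hence $t_0\ge\frac{7\pi}4$, and $A>\frac{5\pi}4$.

\smallskip
By Step~3, Lemma~\ref{lem-far} applies, and it contradicts \eqref{contra}.
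\end{proof}

\section{The main theorem and its proof}

Two facts from Section~1 will be combined. For an extremal function, $U$ equals either $\cos$ or $\frac12\cp_I(U+\cos)$ at each point, for a suitable interval $I$. The model function $U_\ast$ dominates both $\cos$ and $\frac12\cp_I(U_\ast+\cos)$, whatever the interval.

\begin{thm}\label{thm-main}
Let $f(z)=\sum_{k\ge0}a_kz^k$ be analytic in $\D$ with $0<|f|\le1$, and let $n\ge1$.

\smallskip\noindent
$\mathrm{(I)}$ We have $|a_n|\le 2/e$.

\smallskip\noindent
$\mathrm{(II)}$ Equality holds if and only if
\[
 f(z)=\la\exp\frac{\g z^n-1}{\g z^n+1}\,,\qquad |\la|=|\g|=1\,.
\]
\end{thm}

\medskip
\textbf{Comments}.
\begin{itemize}
\item
Theorem~1 of \cite{MSUV} asserts that its conditions (a)--(q) are equivalent to one another and to uniqueness. Theorem~\ref{thm-main} shows that they all hold, for every $n\ge2$ and every normalized extremal function.
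\item
The proof uses neither the entropy inequality of \cite{LZ} nor the cases $n\le7$. That an extremal function has exactly $n$ atoms is obtained only at the end.
\end{itemize}

\begin{proof}
\underline{\textbf{Part (I)}}. Let $f$ be a normalized extremal function. It is a candidate, and by Proposition~\ref{prop-crit} it satisfies the hypothesis of Proposition~\ref{prop-ident}. The difference $U-U_\ast$ is continuous and has period $2\pi n$, so it attains its maximum $d$ at some point $t_0$.

Suppose that $d>0$. Outside the intervals of Proposition~\ref{prop-ident} we have $U=\cos\le U_\ast$ by Lemma~\ref{lem-model}. So $t_0$ belongs to one of these intervals, say $I$. By \eqref{ident} and Proposition~\ref{prop-key},
\[
 d=U(t_0)-U_\ast(t_0)\le\tfrac12\,\cp_I(U-U_\ast)(t_0)\le\tfrac12\,d\,,
\]
which is absurd. Hence $U\le U_\ast$ on $\R$, and \eqref{mean} gives
\[
 M_n=\frac1{2\pi n}\int_0^{2\pi n}U(t)\,dt\le\frac1{2\pi n}\int_0^{2\pi n}U_\ast(t)\,dt=\frac2e\,.
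\]

\medskip
\underline{\textbf{Part (II)}}. The functions listed are the rotations of $f_n$, and they give equality. It remains to show that a normalized extremal function $f$ equals $f_n$.

Since $M_n=2/e$, the proof of Part (I) shows that $U=U_\ast$. In particular $U$ has period $2\pi$, and so does its bounded harmonic extension
\[
 v(\om)=\re\big(e^{-i\om}+Y(z(\om))\big)\,.
\]
Therefore $Y(z(\om+2\pi))-Y(z(\om))$ is an imaginary constant. This constant is zero, because $z(\om)$ has period $2\pi n$. We also have $G(z(\om+2\pi))=e^{-i\om}=G(z(\om))$.

The map $z(\om)$ is locally univalent in $\Hp$. Thus the rule $\s(z(\om))=z(\om+2\pi)$ defines, on a small disk, a map to which Lemma~\ref{lem-rigid} applies. It follows that $z(\om+2\pi)=c\,z(\om)$ throughout $\Hp$. As $\im\om\to\infty$ we have $\chi(\om)-\om\to iR$, so $c=e^{2\pi i/n}$. Hence $G(cz)=G(z)$, and so $f(cz)=f(z)$.

The atoms and masses in \eqref{cand} are therefore invariant under the rotation by $2\pi/n$. Since $N\le n$, there are exactly $n$ equally spaced atoms, each of mass $R/n$. This means that
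\[
 f(z)=\exp\Big(R\,\frac{\g z^n-1}{\g z^n+1}\Big)
\]
for some $\g$ with $|\g|=1$. Finally, $a_n=2\g Re^{-R}=2/e$ forces $\g=1$ and $R=1$.
\end{proof}

\medskip
\textbf{Final remarks}.
\begin{itemize}
\item
The index $n$ enters the comparison argument only through the period of $U$. All the numerical work concerns the single function $U_\ast$, and only two of the coefficients $c_k$ have to be computed.
\item
Instanes, Llinares, and Vukoti\'c \cite{ILV} showed that the Krzy\.z conjecture implies the analogous statement for a family of functionals interpolating between $a_n$ and $2a_0$. Their conclusion is now unconditional.
\item
It was conjectured in \cite{HSZ} that $|a_n|\le(2/e)^{1-1/p}\|f\|_p$ for zero-free $f\in H^p$, $1<p<\infty$. We do not prove this. Our reduction to intervals relies on the fact that $\Theta$ is real on the real axis, which fails when $f$ is not inner.
\end{itemize}

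\end{document}
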